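# The simultaneous Diophantine approximation constant tends to zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let γₙ be the best constant in the analogue of Hurwitz's theorem for n real numbers in the maximum norm. Minkowski's upper bound for γₙ tends to 1/e, and Spohn's bound of 1968 tends to 1/π. We prove that γₙ ≤ 2n^(−1/86), so γₙ → 0. We also prove power decay for all systems of linear forms and for arbitrary sequences in the cube. The proof combines Blichfeldt's density method, which Barg and Nogin used for Grassmannian codes, with a Hilbert-space embedding.

## 1. Introduction

Throughout, $|\cdot|$ is the maximum norm. For a real $n\times m$ matrix $A$, put

$$L(A)=\liminf_{q\in\mathbb Z^m,\ |q|\to\infty}\ |q|^m\min_{p\in\mathbb Z^n}|Aq-p|^n,\qquad \gamma_{m,n}=\sup_A L(A).$$

Thus $\gamma_{m,n}$ is the top of the multidimensional Lagrange spectrum [7]. The *simultaneous approximation constant* is $\gamma_n=\gamma_{1,n}$. It is the infimum of the numbers $c$ such that, for all real $\alpha_1,\dots,\alpha_n$, the inequality

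$$q\max_i|q\alpha_i-p_i|^n<c$$

has infinitely many integer solutions with $q>0$. By Davenport [6], $1/\gamma_n$ is the critical determinant of the star body $|x_0|\max_{1\le i\le n}|x_i|^n\le1$.

### Previous results

Dirichlet's theorem gives $\gamma_n\le1$, and Hurwitz proved $\gamma_1=1/\sqrt5$. No other value is known. The upper bounds for general $n$ have the following limits (see the history in [2, §1]).

| Source | Limit of the bound as $n\to\infty$ |
|---|---|
| Minkowski | $1/e=0.367\ldots$ |
| Blichfeldt, 1914 [3] | $1/(e+e^{-1})=0.324\ldots$ |
| Mullender, 1948 [9] | $8/25=0.32$ |
| Spohn, 1968 [15] | $1/\pi=0.318\ldots$ |

Spohn's inequality is

$$\frac1{\gamma_n}\ge n2^{n+1}\int_0^1\frac{u^{n-1}\,du}{(1+u)^n(1+u^n)}.$$

Nowak [10] showed that a positive term can be added to the right side, and Moshchevitin [8] gave estimates for such a term. Apart from these refinements, Spohn's bound has remained the best for $n\ge3$; see [11]. To my knowledge, it was not known whether $\gamma_n\to0$.

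For systems of linear forms, Minkowski's bound [13, Ch. II, Theorem 3A] is

$$\gamma_{m,n}\le\binom{m+n}{m}\frac{m^mn^n}{(m+n)^{m+n}}.\tag{1}$$

Its right side tends to zero only if both $m$ and $n$ tend to infinity.

### New results

**Theorem 1.** For all $m,n\ge1$,

$$\gamma_n\le 2n^{-1/86}\qquad\text{and}\qquad\gamma_{m,n}\le2\max(m,n)^{-1/100}.$$

This follows from a packing theorem that needs no lattice structure. Call a set $X\subset\mathbb R^m\times\mathbb R^n$ *separated* if every nonzero $(t,x)\in X-X$ with $|t|\le2$ and $|x|\le2$ satisfies $|t|^m|x|^n\ge1$.

**Theorem 2.** If a finite separated set $X$ lies in an axis-parallel box with sides $R_1,\dots,R_{m+n}$, then

$$\#X\le 2\left(\frac{m^4}{n}\right)^{1/86}\prod_{i=1}^{m+n}(R_i+2).$$

**Corollary 3.** Every sequence $x_1,x_2,\ldots$ in $[0,1]^n$ satisfies

$$\inf_{q\ge1}\ \liminf_{i\to\infty}\ q\,|x_{i+q}-x_i|^n\le2n^{-1/86}.$$

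For $n=1$, the left side is the irregularity measure of Chung and Graham [5].

The improvement is asymptotic: with our constants, the bound on $\gamma_n$ falls below $1/\pi$ only for $n>(2\pi)^{86}$. The known lower bounds come from number fields and decay at least exponentially (see [2]), so the true rate of decay remains open.

### The method

Barg and Nogin [1], following Blichfeldt [4] and Rankin [12], replace the disjoint balls of a packing by larger, overlapping mass distributions. They control the overlaps by a quadratic inequality in an auxiliary Euclidean space, and then integrate over the original space.

We borrow the idea of overlapping mass distributions, with two changes. First, we bound the total density in mean square rather than pointwise, as in Siegel's proof of Minkowski's theorem [14]. Second, we use the fact that a separated set gives a whole family of packings, by the boxes $[0,T)^m\times[0,\ell)^n$ with $T^m\ell^n=1$ and $1\le\ell\le2$.

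Each packing gives a vector in one Hilbert space. The new ingredient, Lemma 6, says that suitably translated vectors belonging to different values of $\ell$ cannot be almost equal. Averaging two of them improves the bound on the squared norm by a factor of about $15/16$. We repeat this on scales from about $1/n$ to $1/\sqrt n$, which saves a power of $n$.

## 2. The embedding

Fix a nonempty set $X$ as in Theorem 2, and put

$$D=\frac{\#X}{\prod_i(R_i+2)}.$$

For $T>0$, let $\varphi_T=T^{-m}\mathbf 1_{[0,T)^m}$. For a bounded measurable function $f:\mathbb R^n\to\mathbb R$ with compact support, define $\Phi_Tf\in L^2(\mathbb R^m\times\mathbb R^n)$ by

$$\Phi_Tf(\sigma,z)=\frac1{\sqrt{\#X}}\sum_{(t,x)\in X}\varphi_T(\sigma-t)f(z-x).$$

Write $\langle f,g\rangle_T=\langle\Phi_Tf,\Phi_Tg\rangle$ and $\|f\|_T=\|\Phi_Tf\|_2$. We also use the notation

$$\tau_yf(z)=f(z-y),\qquad C_{f,g}(x)=\int f(z-x)g(z)\,dz,\qquad Q_\lambda=\lambda^{-n}\mathbf 1_{[-\lambda/2,\lambda/2]^n}.$$

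Note that $C_{\tau_yf,g}(x)=C_{f,g}(x+y)$. Expanding the inner product gives

$$\langle f,g\rangle_T=\sum_{(t,x)\in X-X}\omega_T(t,x)\,C_{f,g}(x),\tag{2}$$

where

$$\omega_T(t,x)=\frac{\#\{(v,v')\in X^2:v-v'=(t,x)\}}{\#X}\int\varphi_T(\sigma-t)\varphi_T(\sigma)\,d\sigma .$$

These weights are nonnegative, they vanish unless $|t|<T$, and $\omega_T(0,0)=T^{-m}$.

**Lemma 4.**

(a) $\|\tau_yf\|_T=\|f\|_T$ for every $y\in\mathbb R^n$.

(b) $\|f\|_T\le\|f\|_{T/N}$ for every positive integer $N$.

(c) If $T,\lambda\le2$ and $T^m\lambda^n\le1$, then $\|Q_\lambda\|_T^2=T^{-m}\lambda^{-n}$.

(d) If $f$ is a probability density supported in $[-1,1]^n$, then $D\le\|f\|_T^2$ for $T=1$.

*Proof.* (a) The function $\Phi_T\tau_yf$ is a translate of $\Phi_Tf$.

(b) The function $\varphi_T$ is the average of $N^m$ translates of $\varphi_{T/N}$. Hence $\Phi_Tf$ is an average of translates of $\Phi_{T/N}f$.

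(c) A nonzero difference contributing to (2) would have $|t|<T$ and $|x|<\lambda$. This contradicts separation, so only the zero difference contributes.

(d) The function $\Phi_1f$ has integral $\sqrt{\#X}$, and its support has volume at most $\prod_i(R_i+2)$. Apply the Cauchy–Schwarz inequality. ∎

Parts (c) and (d) with $T=\lambda=1$ give Dirichlet's bound $D\le1$. We will construct probability densities of much smaller norm.

## 3. An inequality for two intervals

For $0<a\le b$, let $k_{a,b}(x)$ be the length of the intersection of two intervals of lengths $a$ and $b$ whose centres differ by $x$. With $s=(a+b)/2$ and $h=(b-a)/2$, we have

$$k_{a,b}(x)=\max(|x|,s)-\max(|x|,h),\qquad 0\le k_{a,b}(x)\le(s-|x|)_+ .\tag{3}$$

Suppose we bring the two lengths closer together and compensate with a random shift. The next lemma shows that the expected overlap never decreases, and that it grows by a fixed factor when the intervals barely meet.

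For $r>0$, let $Y$ and $Z$ be independent random variables with

$$\Pr(Y=15r)=\Pr(Y=-15r)=\tfrac5{12},\qquad\Pr(Y=0)=\tfrac16,$$

$$\Pr(Z=14r)=\Pr(Z=-14r)=\tfrac12.$$

**Lemma 5.** Let $a>0$ and $b\ge a+28r$. Put $a'=a+14r$ and $b'=b-14r$, and define

$$K(x)=\mathbb E\,k_{a,b}(x+Y),\qquad \widetilde K(x)=\mathbb E\,k_{a',b'}(x+Y+Z).$$

Then $K(x)\le\widetilde K(x)$ for all real $x$, and

$$K(x)\le\tfrac78\widetilde K(x)\qquad\text{whenever }\ |x|\ge\tfrac{a+b}2-17r.$$

*Proof.* By scaling, assume $r=1$. Then $h\ge14$, and

$$k_{a',b'}(x)=\max(|x|,s)-\max(|x|,h-14).$$

Put $V(x)=(14-|x|)_+$, so that $\mathbb E|x+Z|=|x|+V(x)$. Since $\max(|x|,s)=\frac12|x-s|+\frac12|x+s|$, we get

$$\mathbb E\max(|x+Z|,s)=\max(|x|,s)+\tfrac12V(x-s)+\tfrac12V(x+s).$$

The function $x\mapsto\mathbb E\max(|x+Z|,h-14)$ is convex and equals $|x|$ for $|x|\ge h$. It is therefore at most $\max(|x|,h)$ everywhere. Subtracting, we obtain

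$$\mathbb E\,k_{a',b'}(x+Z)\ge k_{a,b}(x)+\tfrac12V(x-s).$$

Replace $x$ by $x+Y$, take expectations, and write $d=s-x$. This gives

$$\widetilde K(x)\ge K(x)+\chi(d),\qquad\text{where }\ \chi(d)=\tfrac12\mathbb E\,V(d-Y)\ge0.\tag{4}$$

The first assertion follows.

Both $K$ and $\widetilde K$ are even, so for the second assertion we may assume $x\ge s-17$, that is, $d\le17$. By (3),

$$K(x)\le\psi(d),\qquad\text{where }\ \psi(d)=\mathbb E(d-Y)_+ .$$

We claim that $\psi(d)\le7\chi(d)$ for all $d\le17$. Explicitly,

$$24\psi(d)=10(d+15)_++4d_++10(d-15)_+,$$

$$24\chi(d)=5V(d+15)+2V(d)+5V(d-15).$$

For $d\le-15$ we have $\psi(d)=0$. On $[-15,17]$, both functions are affine between consecutive points of the following table.

| $d$ | −15 | −14 | −1 | 0 | 1 | 14 | 15 | 17 |
|---|---|---|---|---|---|---|---|---|
| $24\psi(d)$ | 0 | 10 | 140 | 150 | 164 | 346 | 360 | 408 |
| $24\chi(d)$ | 70 | 65 | 26 | 28 | 26 | 65 | 70 | 60 |

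Every column satisfies $\psi\le7\chi$, which proves the claim. Now (4) gives $\widetilde K(x)\ge K(x)+\frac17\psi(d)\ge\frac87K(x)$. ∎

## 4. The overlap inequality

A *pattern of width $w$* is a finitely supported probability measure $P$ on

$$\{(u,y)\in\mathbb R\times\mathbb R^n:\ u\ge0,\ \ u+2|y|\le w\}.$$

For each $\ell\ge1$, it defines a probability density

$$f_\ell=\int\tau_yQ_{\ell+u}\,dP(u,y).$$

This density is at most $\ell^{-n}$. It is supported in the cube of side $\ell+w$ centred at the origin.

**Lemma 6.** Let $(f_\ell)$ come from a pattern of width $w>0$. Suppose that $1\le\ell\le2$ and $T^m\ell^n\le1$. Let $\mathbf Y\in\mathbb R^n$ have independent coordinates distributed as $Y$, with $r=w/2$. Then

$$\mathbb E\langle\tau_{\mathbf Y}f_\ell,\,f_{\ell+15w}\rangle_T\le\frac78e^{63nw^2}\|f_{\ell+7w}\|_T\,\|f_{\ell+8w}\|_T+T^{-m}(\ell+15w)^{-n}.$$

*Proof.* Let $\mathbf Z$ be independent of $\mathbf Y$, with independent coordinates distributed as $Z$. We first show that every $x\in\mathbb R^n$ with $|x|\ge\ell$ satisfies

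$$\mathbb E\,C_{f_\ell,f_{\ell+15w}}(x+\mathbf Y)\le\frac78e^{63nw^2}\,\mathbb E\,C_{f_{\ell+7w},f_{\ell+8w}}(x+\mathbf Y+\mathbf Z).\tag{5}$$

Both expectations are integrals with respect to $P\times P$, so it suffices to compare the integrands. Fix $(u,y)$ and $(u',y')$ in the support of $P$, and put

$$a=\ell+u,\qquad b=\ell+15w+u',\qquad \xi=x+y-y'.$$

Then $14w\le b-a\le16w$. So Lemma 5 applies, with

$$a'=\ell+7w+u,\qquad b'=\ell+8w+u'.$$

By independence of the coordinates, the two integrands are

$$(ab)^{-n}\prod_{i=1}^nK(\xi_i)\qquad\text{and}\qquad(a'b')^{-n}\prod_{i=1}^n\widetilde K(\xi_i).$$

Some coordinate has $|x_i|\ge\ell$. For that coordinate,

$$|\xi_i|\ge\ell-\frac{w-u}2-\frac{w-u'}2=\frac{a+b}2-17r.$$

Apply the second assertion of Lemma 5 to this coordinate and the first assertion to all the others. This gives

$$\prod_iK(\xi_i)\le\frac78\prod_i\widetilde K(\xi_i).$$

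Also $ab\ge1$ and $a'b'-ab=7w(b-a-7w)\le63w^2$. Hence $(ab)^{-n}\le e^{63nw^2}(a'b')^{-n}$, and (5) follows.

Now let $(t,x)$ be a nonzero difference with $\omega_T(t,x)>0$. Then $|t|<T\le1$. If $|x|<\ell$, we would have $|x|\le2$ and $|t|^m|x|^n<1$, contrary to separation. So (5) applies to $x$.

Multiply (5) by $\omega_T(t,x)$, sum over the nonzero differences, and use (2). On the left, the omitted zero difference contributes at most

$$T^{-m}\sup f_{\ell+15w}\le T^{-m}(\ell+15w)^{-n}.$$

On the right, its contribution is nonnegative. Therefore

$$\mathbb E\langle\tau_{\mathbf Y}f_\ell,f_{\ell+15w}\rangle_T\le\frac78e^{63nw^2}\,\mathbb E\langle\tau_{\mathbf Y+\mathbf Z}f_{\ell+7w},f_{\ell+8w}\rangle_T+T^{-m}(\ell+15w)^{-n}.$$

The Cauchy–Schwarz inequality and Lemma 4(a) complete the proof. ∎

## 5. Proof of Theorem 2

If $n<10^4m^4$, then $2(m^4/n)^{1/86}>1$, and the theorem follows from $D\le1$. So assume $n\ge10^4m^4$. Put

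$$w_j=16^j\cdot\frac{100m^2}n\qquad(j\ge0).$$

Then $w_0\le n^{-1/2}\le1/100$. Let $J\ge0$ be the largest integer with $w_J\le n^{-1/2}$.

### The densities

Let $\mathbf Y_0,\dots,\mathbf Y_{J-1}$ be independent, with $\mathbf Y_j$ distributed as in Lemma 6 for $w=w_j$. For $\ell\ge1$, define random probability densities by

$$f_{0,\ell}=Q_{\ell+w_0},\qquad f_{j+1,\ell}=\tfrac12\tau_{\mathbf Y_j}f_{j,\ell}+\tfrac12f_{j,\ell+15w_j}.\tag{6}$$

The family $(f_{j,\ell})_\ell$ comes from a pattern $P_j$ of width $w_j$ that depends only on $\mathbf Y_0,\dots,\mathbf Y_{j-1}$. Indeed, $P_0$ is the point mass at $(w_0,0)$, and $P_{j+1}$ is the average of the translates of $P_j$ by $(0,\mathbf Y_j)$ and by $(15w_j,0)$. Either translation increases $u+2|y|$ by at most $15w_j$.

Call a pair $(\ell,T)$ *allowed at level $j$* if

$$1\le\ell\le2-w_j\qquad\text{and}\qquad T\ge\tfrac12\ell^{-n/m}.$$

Let $E_j$ be the supremum of $\mathbb E\|f_{j,\ell}\|_T^2$ over these pairs.

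The pair $(1,1)$ is allowed at level $J$, and $f_{J,1}$ is always supported in $[-1,1]^n$. So Lemma 4(d) gives

$$D\le E_J.\tag{7}$$

### The initial bound

Let $(\ell,T)$ be allowed at level $0$. Put $\lambda=\ell+w_0\le2$ and $T_0=\lambda^{-n/m}\le1$. By Bernoulli's inequality,

$$\frac T{T_0}\ge\frac12\left(1+\frac{w_0}2\right)^{n/m}\ge\frac{nw_0}{4m}=25m.$$

Let $N=\lceil T/T_0\rceil$. Then $T/N\le T_0$ and $NT_0/T\le1+1/(25m)$. By Lemma 4(b) and (c),

$$\|Q_\lambda\|_T^2\le\|Q_\lambda\|_{T/N}^2=(NT_0/T)^m\le e^{1/25}.$$

Thus

$$E_0\le e^{1/25}.\tag{8}$$

### The recursion

We claim that, for $0\le j<J$,

$$E_{j+1}\le\frac{15}{16}e^{63nw_j^2}E_j+\frac{16^{-j}}{200}.\tag{9}$$

Write $w=w_j$, and let $(\ell,T)$ be allowed at level $j+1$. By Lemma 4(b), dividing $T$ by a power of $2$ does not decrease the norm. We may therefore assume

$$\tfrac12\ell^{-n/m}\le T\le\ell^{-n/m}.$$

For every $\ell'\in[\ell,\ell+15w]$, the pair $(\ell',T)$ is allowed at level $j$. Hence $\mathbb E\|f_{j,\ell'}\|_T^2\le E_j$. By Cauchy–Schwarz, it follows that

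$$\mathbb E\big[\|f_{j,\ell+7w}\|_T\,\|f_{j,\ell+8w}\|_T\big]\le E_j.$$

Next we bound the last term in Lemma 6. Using $\ell\le2$, the inequality $1+v\ge2^v$ on $[0,1]$, and $m\le nw$, we get

$$T^{-m}(\ell+15w)^{-n}\le2^m(1+2w)^{-n}\le2^{m-2nw}\le2^{-nw}\le\frac1{nw}\le\frac{16^{-j}}{100}.$$

Expand the squared norm of (6), use Lemma 4(a), and apply Lemma 6 conditionally on $P_j$:

$$\begin{aligned}
\mathbb E\|f_{j+1,\ell}\|_T^2
&=\tfrac14\mathbb E\|f_{j,\ell}\|_T^2+\tfrac14\mathbb E\|f_{j,\ell+15w}\|_T^2+\tfrac12\mathbb E\langle\tau_{\mathbf Y_j}f_{j,\ell},f_{j,\ell+15w}\rangle_T\\
&\le\tfrac12E_j+\tfrac7{16}e^{63nw^2}E_j+\tfrac1{200}16^{-j}.
\end{aligned}$$

This proves (9).

### Conclusion

We have

$$\sum_{j<J}63nw_j^2\le\frac{63}{255}\,nw_J^2<\frac14,\qquad \frac1{200}\sum_{j\ge0}\left(\frac{16}{15}\right)^{j+1}16^{-j}=\frac1{175}.$$

So (7), (8) and (9) give

$$D\le e^{1/4}\left(e^{1/25}+\frac1{175}\right)\left(\frac{15}{16}\right)^J<1.4\left(\frac{15}{16}\right)^J.$$

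Since $43\ln(16/15)>2.775>\ln16$, we have $15/16<16^{-1/43}$. By maximality of $J$, we also have $16^J>\sqrt n/(1600m^2)$. Finally, $1600^{1/43}<1.2$. Therefore

$$D<1.4\left(\frac{1600m^2}{\sqrt n}\right)^{1/43}<2\left(\frac{m^4}n\right)^{1/86}.\qquad∎$$

## 6. Proofs of Theorem 1 and Corollary 3

*Proof of Theorem 1.* Suppose $0<c<L(A)$. Choose $q_0$ such that $|q|^m|Aq-p|^n\ge c$ for all integer vectors $q,p$ with $|q|>q_0$.

Since $L(A)>0$, we have $Aq\notin\mathbb Z^n$ for every nonzero $q\in\mathbb Z^m$. Hence there is an $\varepsilon>0$ such that $|Aq-p|>2\varepsilon$ for all integer pairs $(q,p)\ne(0,0)$ with $|q|\le q_0$.

Put $\beta=(\varepsilon^n/c)^{1/m}$, and consider the lattice

$$\Gamma=\{(\beta q,\ \varepsilon^{-1}(Aq-p)):q\in\mathbb Z^m,\ p\in\mathbb Z^n\}.$$

Its determinant is $\beta^m\varepsilon^{-n}=1/c$. A nonzero $(t,x)\in\Gamma$ with $|x|\le2$ has $|q|>q_0$, so

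$$|t|^m|x|^n=c^{-1}|q|^m|Aq-p|^n\ge1.$$

Thus $\Gamma$ is separated. Apply Theorem 2 to $\Gamma\cap[0,R]^{m+n}$ and let $R\to\infty$. This gives $c\le2(m^4/n)^{1/86}$.

Separation is symmetric in the two factors, so the same bound holds with $m$ and $n$ interchanged. With $\mu=\min(m,n)$ and $\nu=\max(m,n)$, we obtain

$$\gamma_{m,n}\le2(\mu^4/\nu)^{1/86}.\tag{10}$$

Taking $m=1$ proves the first assertion.

For the second assertion there are two cases. If $\mu\le\nu^{1/50}$, then (10) gives

$$\gamma_{m,n}\le2\nu^{-0.92/86}\le2\nu^{-1/100}.$$

If $\mu>\nu^{1/50}$, we use (1). The Stirling ratio $k!/(k^ke^{-k}\sqrt{2\pi k})$ decreases to $1$, so

$$\gamma_{m,n}\le\sqrt{\frac{m+n}{2\pi mn}}\le\mu^{-1/2}<\nu^{-1/100}.\qquad∎$$

*Proof of Corollary 3.* Suppose the left side exceeds $c>0$, and fix $M>0$. There is an $i_0$ such that $q|x_{i+q}-x_i|^n\ge c$ for all $i>i_0$ and all $1\le q\le2cM^n$. For every $N$, the set

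$$\left\{\left(\frac{i}{cM^n},\,Mx_i\right):i_0<i\le i_0+N\right\}\subset\mathbb R\times\mathbb R^n$$

is then separated. Theorem 2 gives

$$N\le2n^{-1/86}\left(\frac N{cM^n}+2\right)(M+2)^n.$$

Divide by $N$, let $N\to\infty$, and then let $M\to\infty$. We obtain $c\le2n^{-1/86}$. ∎
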